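\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\numberwithin{equation}{section}

\begin{document}
\title{On periodic Strichartz estimates beyond $L^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the line, solutions of the linear Schr\"odinger equation with $L^2$ data belong to $L^q_tL^r_x$ whenever $\frac2q+\frac1r=\frac12$. On the circle, these estimates have been known with an arbitrarily small loss of derivatives for $r\le 6$ since Bourgain's work of 1993, and this is also the limit of the decoupling method. We prove that they hold, with a logarithmic loss, for all $r\le r_0$, where $r_0>6$ is an absolute constant. In particular the loss of $\frac16$ derivative in the periodic $L^4_tL^\infty_x$ estimate, which appears as a threshold in recent work on the binormal flow, is not optimal. The main step is an inverse theorem with polynomial bounds for the $L^6$ estimate: a level set can nearly saturate it only at times when it carries a large part of the mass of the solution.
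\end{abstract}

\maketitle

\section{Introduction}

\subsection{The framework}
A pair $(q,r)$ is called admissible if
$$
\frac2q+\frac1r=\frac12,\qquad 2\le r\le\infty .
$$
For these pairs the free Schr\"odinger evolution maps $L^2(\R)$ to $L^q_tL^r_x$. We are concerned with the corresponding estimates on the circle $\T=\R/\Z$, that is, with the question of whether
\begin{equation}\label{Str}
\|e^{it\partial_x^2}\phi\|_{L^q([0,1];L^r(\T))}\le C_\varepsilon\|\phi\|_{H^\varepsilon(\T)}\qquad\text{for all }\varepsilon>0 .
\end{equation}
By interpolation with the conservation of mass, \eqref{Str} becomes stronger as $r$ increases. The strongest case is $(q,r)=(4,\infty)$.

Bourgain \cite{B93} proved \eqref{Str} for $q=r=6$, hence for all admissible pairs with $r\le6$, and showed that some loss is necessary at $r=6$. This case is now very well understood. It follows from the decoupling theorem of Bourgain and Demeter \cite{BD}. The loss at frequency $N$ was reduced to a power of $\log N$ in \cite{GMW,GLY}, and recently to the sharp $(\log N)^{1/6}$ in \cite{DFGGL,LY}.

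Much less is known for $r>6$. The general estimates of Burq, G\'erard and Tzvetkov \cite{BGT} lose $\frac1q$ derivatives. The $L^6$ estimate and the Sobolev embedding give the smaller loss $\frac16-\frac1r+\varepsilon$, and to our knowledge this has not been improved for any $r>6$. Dasu, Jung, Li and Madrid \cite{DJLM} showed that the mixed norm decoupling inequality which would imply \eqref{Str} is false in this range; see also the discussion in the appendix of \cite{KNS}. The problem was brought up again by Banica, Luc\`a, Tzvetkov and Vega \cite{BLTV}. They control the speed of a vortex filament by the $L^\infty_x$ norm of a periodic Schr\"odinger wave, and this is the origin of the condition $s>\frac16$ under which they obtain a limit curve at the singular time. They point to \eqref{Str} with $(q,r)=(4,\infty)$ as an open problem.

\subsection{Main results}
Our first result establishes \eqref{Str} in a range that goes beyond $r=6$. We write $e(x)=e^{2\pi ix}$. After a rescaling of time, a solution with frequencies at most $N\geq3$ has the form
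\begin{equation}\label{wave}
u(t,x)=\sum_{|n|\le N}a_n\,e(n^2t+nx),\qquad (t,x)\in\T^2 .
\end{equation}
We call such a function a \emph{wave}. Note that $\|u\|_{L^2(\T^2)}=\|a\|_{\ell^2}$.

\begin{theorem}\label{thmStr}
There exist $r_0>6$ and $C>0$ such that, for every admissible pair with $r\le r_0$ and every wave $u$,
\begin{equation}\label{Strlog}
\|u\|_{L^q_tL^r_x(\T^2)}\le C(\log N)^C\|a\|_{\ell^2}.
\end{equation}
In particular \eqref{Str} holds for $2\le r\le r_0$. For admissible pairs with $r>r_0$ it holds with $H^\varepsilon$ replaced by $H^s$, $s>\frac1{r_0}-\frac1r$. Thus
\begin{equation}\label{L4Linfty}
\|e^{it\partial_x^2}\phi\|_{L^4([0,1];L^\infty(\T))}\le C_s\|\phi\|_{H^s(\T)}\qquad\text{for all } s>\frac1{r_0},\quad\text{where }\frac1{r_0}<\frac16 .
\end{equation}
\end{theorem}

By scaling, the exponent $q$ in \eqref{Strlog} cannot be increased. For $r\geq 6$ the logarithm cannot be removed, since interpolation would then remove it from the $L^6$ estimate. The gain $r_0-6$ given by the proof is very small and we have not computed it. The estimate \eqref{Str} for $(q,r)=(4,\infty)$ remains open.

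The bound \eqref{L4Linfty} transfers to the spaces $X^{s,b}$, $b>\frac12$, by \cite[Lemma 2.9]{Tao}. It can therefore replace the $L^6$ estimate at the end of Section 4 of \cite{BLTV}, which lowers the threshold $\frac16$ there to $\frac1{r_0}$.

Theorem \ref{thmStr} follows from a description of the sets on which the $L^6$ estimate is nearly sharp. Let $\|a\|_{\ell^2}\le1$. The set $\{|u|\ge\lambda\}$ has measure at most $\lambda^{-6}$, up to logarithms, and by conservation of mass each of its time slices has measure at most $\lambda^{-2}$. For Weyl sums the first bound is attained through the Talbot effect: on a set of times of measure about $\lambda^{-4}$ the solution is a comb of height $\lambda$, so that the second bound is attained as well. Our second result says that the first bound cannot be attained without the second. We denote by $E_t=\{x:(t,x)\in E\}$ the slices of a set $E\subset\T^2$.

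\begin{theorem}\label{thmInv}
There exist $c_0\in(0,1)$ and $C>0$ with the following property. Let $u$ be a wave with $\|a\|_{\ell^2}\le1$, let $\lambda\ge1$ and let $0<\theta\le1$. If $E\subset\{|u|\ge\lambda\}$ is measurable and
$$
|E_t|\le\theta\lambda^{-2}\qquad\text{for all }t,
$$
then
\begin{equation}\label{inv}
|E|\le C(\log N)^C\,\theta^{c_0}\lambda^{-6}.
\end{equation}
\end{theorem}

The closest earlier result concerns the norm $L^4_xL^\infty_t$, with the variables in the opposite order. For that norm Demeter \cite{D} has just improved the exponent $\frac13$ of Moyua and Vega \cite{MV}, which is also the one given by the $L^6$ estimate. The critical height in that problem is $\lambda=N^{1/3}$. It lies in the range $\lambda>N^{1/4}$, where the $TT^*$ argument of \cite{B93} applies with the absolute value of the kernel. For $L^4_tL^\infty_x$ the critical height is $N^{1/6}$, and for \eqref{Strlog} we need all heights down to a power of $\log N$. We therefore have to use the oscillation of the kernel.

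\subsection{Outline of the proof}
Let $D=\lambda^2$, and suppose that $|E|$ is about $D^{-3}$ although $\theta$ is small. We study $E$ on the cosets of the finite groups $G_d=(\frac1d\Z/\Z)^2$. On such a coset, $u$ is a quadratic exponential sum modulo $d$. An $L^2$ argument shows that for most $d\le D$ a coset contains essentially at most one point of $E$. The proof then has three steps.

First, we find a prime $p$ such that the mass $|a_n|^2$ is equidistributed modulo a fixed high power $L=p^k$. Modulo $p$ this follows by averaging over $p$. The passage to $p^2$ is a sum-product statement, and the passage to higher powers follows from Bessel's inequality.

Second, we show that the points of $E$ remain isolated in their cosets for most $d$ somewhat \emph{larger} than $D$. Neighbours at the same time are excluded because $\theta$ is small. Neighbours at different times are excluded by estimating high moments of sums of few Gauss sums. An entropy inequality carries this information over to moduli divisible by $L$.

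Third, we evolve $\one_E$ by rational times with denominators near $D/M$, where $M$ is slightly less than $L^{1/2}$, and we average. The resulting function correlates with $u$ at height $M^{1/2}$. By the second step it is well distributed on the cosets of $G_L$. A bilinear estimate for Gauss sums modulo $L$ shows that these two properties are incompatible.

Several of the tools come from elsewhere. The square functions of Section \ref{secPre} are an arithmetic form of the high-low method of Guth, Maldague and Wang \cite{GMW}; residue classes were used for this purpose in \cite{GLY,DFGGL,LY}. The sum-product argument follows the scheme of Bourgain, Katz and Tao \cite{BKT}; see \cite{B08,Chu} for related results in residue rings. The use of high moments over a small set is Karatsuba's method for double character sums \cite{Ka}. The bilinear estimate is proved by Vinogradov's method \cite[Chapter 8]{IK}, with Linnik's $p$-adic counting \cite{Li}. The square root barrier that it overcomes is analogous to the one broken for special families of chirps in \cite{BDFKK}.

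Section \ref{secPre} contains the $L^2$ tools. In Section \ref{secFin} we prove two estimates modulo prime powers. The three steps above are carried out in Sections \ref{secExt}, \ref{secIso} and \ref{secInv}, and Theorem \ref{thmStr} is deduced in Section \ref{secStr}.

\section{Preliminaries}\label{secPre}
All moduli $d$ below are odd, of size $N^{O(1)}$, and have a bounded number of prime factors. The constants $C$ may depend on these bounds. Norms and scalar products are taken on $\T^2$, whose points we denote by $w=(t,x)$. We write $e_d(x)=e(x/d)$, and fractions inside $e_d$ are computed modulo $d$.

\subsection{Rational translations}
Let $G_d=(\frac1d\Z/\Z)^2$ and let $A_df(w)$ be the mean of $f$ on $w+G_d$. The operator $A_d$ is the orthogonal projection on the characters $e(\tau t+\xi x)$ with $d\mid\tau$ and $d\mid\xi$. Let $\Pi$ be the projection on the characters with $\tau=\xi^2$, and $\Pi_d$ the projection on those with $\tau\equiv\xi^2\pmod d$. Finally, let $K_d$ be the self-adjoint Fourier multiplier whose symbol is the Ramanujan sum
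$$
c_d(\tau-\xi^2)=\sum_{\alpha\in(\Z/d)^\times}e_d\big(\alpha(\tau-\xi^2)\big).
$$
The evaluation of quadratic Gauss sums gives
\begin{equation}\label{kernel}
K_df(w)=d^{-1/2}\sum_{\alpha\in(\Z/d)^\times}\ \sum_{\beta\in\Z/d}\epsilon_d(\alpha)\,e_d\Big(\frac{\beta^2}{4\alpha}\Big)f\Big(w+\frac{(\alpha,\beta)}d\Big),
\end{equation}
where $|\epsilon_d(\alpha)|=1$, and $\epsilon_d(\alpha)=1$ if $d$ is a square. With $\varphi$ denoting Euler's function, we have
\begin{equation}\label{Kprop}
|K_df|\le d^{3/2}A_d|f|,\qquad K_d\Pi=\varphi(d)\Pi,\qquad d\,\Pi_d=\sum_{m\mid d}K_m .
\end{equation}

\subsection{Square functions}
Let $u$ be a wave with $\|u\|_2\le1$. For $b\in\Z/d$ let $u_b$ be the part of \eqref{wave} with $n\equiv b\pmod d$. Then
\begin{equation}\label{local}
u\Big(w+\frac{(\alpha,\beta)}d\Big)=\sum_{b\in\Z/d}u_b(w)\,e_d(\alpha b^2+\beta b).
\end{equation}
We set
$$
g_d=\sum_{b\in\Z/d}|u_b|^2,\qquad \omega_d=\sum_{n\ne n',\ d\mid n-n'}|a_n|^2|a_{n'}|^2 .
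$$
The function $g_d$ is $G_d$-invariant. Since the frequencies $(n^2-n'^2,n-n')$, $n\neq n'$, are distinct,
\begin{equation}\label{var}
\big\|g_d-\|u\|_2^2\big\|_2^2=\omega_d .
\end{equation}

\begin{lemma}\label{lemL4}
If $d$ is squarefree, then $A_d(|u|^4)\le Cg_d^2$. If $d=d'p^j$, with $p$ prime, $j\geq1$ and $d'$ squarefree and prime to $p$, then $A_d\big((|u|^2-g_p)^2\big)\le Cg_d^2$.
\end{lemma}
\begin{proof}
By \eqref{local}, both means are sums of $u_{b_1}\overline{u_{b_2}u_{b_3}}u_{b_4}$ over the quadruples with
$$
b_1+b_4\equiv b_2+b_3,\qquad (b_1-b_2)(b_1-b_3)\equiv0\pmod d .
$$
In the second case there is the additional condition $p\nmid b_1-b_2$. Hence $\{b_1,b_4\}=\{b_2,b_3\}$ modulo each prime power dividing $d$. Each of the two pairs thus determines the other up to $C$ choices, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lemTail}
For $K\ge C$ we have
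$$
\int_{\{g_d\ge K\}}g_d^2\le C(\log N)^2\,\frac{\omega_d}K .
$$
\end{lemma}
\begin{proof}
We may assume $K\le 2N+1$, since $g_d\le 2N+1$. Let $\ell\in[K/4,K/2]$ be a prime not dividing $d$. Since $g_d\le\ell g_{d\ell}$, the set $\{g_d\ge K\}$ is contained in the $G_\ell$-invariant set $\{g_{d\ell}\ge2\}$. Lemma \ref{lemL4}, applied to each $u_b$ with modulus $\ell$, and Minkowski's inequality give $A_\ell(g_d^2)\le Cg_{d\ell}^2$. By \eqref{var},
$$
\int_{\{g_d\ge K\}}g_d^2\le C\int_{\{g_{d\ell}\ge2\}}g_{d\ell}^2\le C\omega_{d\ell}.
$$
We now average over $\ell$. There are at least $K/(C\log N)$ choices, and at most $C\log N$ of them divide a given difference $n-n'\neq0$.
\end{proof}

For $d=1$ we have $g_1=|u|^2$, and we recover the $L^6$ estimate with a logarithmic loss: for every wave,
\begin{equation}\label{L6}
\|u\|_6\le C(\log N)^{1/2}\|u\|_2 .
\end{equation}

\subsection{Averages over the modulus}
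A \emph{random modulus} is a product of a bounded number of distinct primes, chosen uniformly in prescribed intervals $[Y_i,2Y_i]$ with $Y_i$ large. It is comparable to its \emph{size} $\prod Y_i$, which we also denote by $d$ when it appears outside an expectation. Counting primes as above, for every integer $n\neq0$ we get
\begin{equation}\label{gcd}
\E\gcd(d,n)+d\,\PP(d\mid n)\le C\big(\log N\,\log(2+|n|)\big)^C .
\end{equation}

A \emph{step function} is a function that is constant on the squares of a grid of $\T^2$ of mesh $1/R$, where $R\le N^{O(1)}$ is an integer. It satisfies $\|f(\cdot+y)-f\|_2^2\le CR|y|\|f\|_2^2$. The frequencies larger than $KR$ therefore carry at most a fraction $C/K$ of $\|f\|_2^2$, and
\begin{equation}\label{step}
\sum_{\tau,\xi}\log^{B}(2+|\tau|+|\xi|)\,|\hat f(\tau,\xi)|^2\le C_B(\log N)^{B}\|f\|_2^2\qquad\text{for every }B\geq 0.
\end{equation}
The operators $A_d$, $K_d$ and $\Pi_d$ map step functions to step functions.

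\begin{lemma}\label{lemAv}
Let $d$ be a random modulus, and for each value of $d$ let $f_d$ be a step function. Then
\begin{align}
\Big\|\E\Big(A_df_d-\int f_d\Big)\Big\|_2^2&\le\frac{C(\log N)^C}{d}\,\E\|A_df_d\|_2^2,\label{av1}\\
\Big\|\E\Big(\frac{K_df_d}{\varphi(d)}-\Pi f_d\Big)\Big\|_2^2&\le\frac{C(\log N)^C}{d^2}\,\E\sum_{m\mid d}|\langle K_mf_d,f_d\rangle| .\label{av2}
\end{align}
\end{lemma}
\begin{proof}
At a frequency $(\tau,\xi)\ne0$, the Cauchy--Schwarz inequality gives
$$
|\E\,\widehat{A_df_d}|^2\le\PP(d\mid\tau,\ d\mid\xi)\ \E|\widehat{A_df_d}|^2 .
$$
Summing and using \eqref{gcd} and \eqref{step}, we obtain \eqref{av1}.

In \eqref{av2} only the frequencies with $n=\tau-\xi^2\ne0$ occur. Since $|c_d(n)|\le\gcd(d,n)$,
$$
\Big|\E\,\frac{c_d(n)}{\varphi(d)}\hat f_d\Big|^2\le \frac C{d^2}\,\E\gcd(d,n)\cdot\E\big(\gcd(d,n)|\hat f_d|^2\big)\le\frac C{d^2}\,\E\gcd(d,n)\cdot\E\sum_{m\mid d}m|\widehat{\Pi_mf_d}|^2 .
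$$
We sum in the same way and use $m\|\Pi_mf\|_2^2=\sum_{m'\mid m}\langle K_{m'}f,f\rangle$.
\end{proof}

\section{Two estimates modulo prime powers}\label{secFin}
In this section $p$ is a sufficiently large prime.

\subsection{A sixth moment modulo $p^2$}
\begin{prop}\label{propSP}
There is $c_2>0$ with the following property. If the elements of $\Xi\subset\Z/p^2$ are distinct modulo $p$, then for all complex numbers $\zeta_b$,
$$
p^{-4}\sum_{\alpha,\beta\in\Z/p^2}\Big|\sum_{b\in\Xi}\zeta_b\,e_{p^2}(\alpha b^2+\beta b)\Big|^6\le p^{1-c_2}\Big(\sum_{b\in\Xi}|\zeta_b|^2\Big)^3 .
$$
\end{prop}

We use two standard facts about finite subsets of an abelian group \cite[Chapters 2 and 6]{TV}. In both, $K\ge2$.

The first is the Balog--Szemer\'edi--Gowers theorem. Suppose that $|X|,|Y|\le n$, and that $x+y$ takes at most $n$ values on some set of at least $n^2/K$ pairs in $X\times Y$. Then there are $X'\subset X$ and $Y'\subset Y$ with $|X'|,|Y'|\ge K^{-C}n$ and $|X'+Y'|\le K^Cn$.

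The second follows from the Pl\"unnecke--Ruzsa inequalities. If $X,Y_1,\dots,Y_j$ have at least $n/K$ elements and $|X+Y_i|\le Kn$ for all $i$, then $|X\pm Y_1\pm\dots\pm Y_j|\le K^{C_j}n$.

\begin{proof}
Suppose that there is no such $c_2$. We work along a sequence $p\to\infty$, and in this proof $\lesssim$ and $\approx$ hide factors $p^{o(1)}$.

\emph{Step 1: points and lines.} Let $\gamma(b)=(b,b^2)$, and let $\varrho(z)$ be the number of representations $z=\gamma(b_1)-\gamma(b_2)+\gamma(b_3)$ with $b_i\in\Xi$. The sixth moment with all $\zeta_b=1$ is $\sum\varrho^2$. The sum of $\varrho$ over a residue class modulo $p$ is at most $2|\Xi|$, because the class and $b_2$ determine $\{b_1,b_3\}$.

Normalize $\sum|\zeta_b|^2=1$, discard the coefficients smaller than $1/p$ and decompose the others dyadically. After replacing $\Xi$ by a subset, we get $\sum\varrho^2\gtrsim p|\Xi|^3$. Since $\sum\varrho=|\Xi|^3$ and $\varrho\le2|\Xi|$, we have $|\Xi|\approx p$, and there are $\gtrsim p^2$ points $z$ with $\varrho(z)\gtrsim p$. Each class modulo $p$ contains $\lesssim1$ of them. We may therefore assume that they are distinct modulo $p$ and do not belong to $\gamma(\Xi)$.

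The differences $y=\gamma(b_1)-\gamma(b_2)$, $b_1\ne b_2$, are also distinct modulo $p$. If $z-y\in\gamma(\Xi)$, then the point $(z_1,z_2-z_1^2)$ lies on the line with slope $-2y_1$ and intercept $y_2+y_1^2$. We have thus found points and lines in $(\Z/p^2)^2$, distinct modulo $p$, with $\gtrsim p^3$ incidences. There are at most $p^2$ of each. By successive deletions we may assume that every point and every line takes part in $\gtrsim p$ incidences.

\emph{Step 2: small sumsets.} Move one of the points to the origin. The lines through it have slopes $s$ that are distinct modulo $p$. The other points on the line of slope $s$ are of the form $(x,sx)$ with $x$ a unit. Let $Z_s$ be the set of the corresponding values $1/x$, which are distinct modulo $p$. Any other line through such a point avoids the origin modulo $p$. It therefore has an equation $\alpha x+\beta y=1$, and $\alpha+s\beta\in Z_s$. We obtain a set $\mathcal L$ of at most $p^2$ pairs $(\alpha,\beta)$ such that the sets
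$$
\mathcal L_s=\{(\alpha,\beta)\in\mathcal L:\ \alpha+s\beta\in Z_s\}
$$
satisfy $\sum_s|\mathcal L_s|\gtrsim p^3$.

By H\"older's inequality, $\sum_{s_1,s_2,s}|\mathcal L_{s_1}\cap\mathcal L_{s_2}\cap\mathcal L_s|\gtrsim p^5$, and the triples with a repetition contribute at most $3p^4$. So we can fix $s_1\ne s_2$ such that the intersection has $\gtrsim p^2$ elements for $\gtrsim p$ other values of $s$. Now
$$
\alpha+s\beta=\frac{s_2-s}{s_2-s_1}\big((\alpha+s_1\beta)+\mu(\alpha+s_2\beta)\big),\qquad \mu=\frac{s-s_1}{s_2-s},
$$
and these $\mu$ are units, distinct modulo $p$. The Balog--Szemer\'edi--Gowers theorem gives sets $X_\mu\subset Z_{s_1}$ and $Y_\mu\subset Z_{s_2}$ of size $\approx p$ with $|X_\mu+\mu Y_\mu|\lesssim p$. By the Cauchy--Schwarz inequality applied to the sets $X_\mu\times Y_\mu$, there is $\mu_0$ such that both $X_\mu\cap X_{\mu_0}$ and $Y_\mu\cap Y_{\mu_0}$ have size $\approx p$ for $\gtrsim p$ values of $\mu$. Put $Y=Y_{\mu_0}$. In the chain
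$$
\mu_0Y,\qquad X_\mu\cap X_{\mu_0},\qquad \mu(Y_\mu\cap Y),\qquad \mu Y,
$$
any two consecutive sets have a sumset of size $\lesssim p$. Hence $|Y+\kappa Y|\lesssim p$, uniformly for $\kappa$ in the set $\Lambda$ of the quotients $\mu/\mu_0$.

\emph{Step 3: conclusion.} The chain $Y,\kappa_1Y,\kappa_1\kappa_2Y$ gives the same bound for $\kappa\in\Lambda\Lambda$. It then holds whenever $\kappa$ is a signed sum of at most seven elements of $\Lambda\Lambda\cup\{1\}$. The set $\Lambda$ consists of $\gtrsim p$ elements that are distinct modulo $p$, and
$$
\Big|\sum_{\kappa,\kappa'\in\Lambda}e_p(h\kappa\kappa')\Big|\le p^{1/2}|\Lambda|\qquad\text{for } p\nmid h .
$$
By Fourier inversion, every $n\in\Z/p$ is the reduction of some $\kappa_n\in\Lambda\Lambda+\Lambda\Lambda+\Lambda\Lambda$. The $p$ elements $\kappa_{n+1}-\kappa_n-1$ are multiples of $p$, and their sum is $-p\ne0$ in $\Z/p^2$. One of them, say $\kappa$, is therefore a nonzero multiple of $p$. As the elements of $Y$ are distinct modulo $p$, we get $|Y+\kappa Y|=|Y|^2\approx p^2$. This is a contradiction.
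\end{proof}

\subsection{A bilinear estimate modulo $p^k$}
The functions in the next statement may be supported on only $L^{2/5}$ of the $L^2$ points, far too few for orthogonality to give any cancellation.

\begin{prop}\label{propBil}
There exist a positive multiple $k$ of $30$ and constants $c_1\in(0,1)$, $C>0$ with the following property. Let $L=p^k$, and let $f,f'$ be functions on $(\Z/L)^2$ such that $|f|$ and $|f'|$ have mean at most $1$ on every residue class modulo $p^{k/5}$. Then
$$
\Big|L^{-4}\sum_{\substack{\alpha,\beta,\alpha',\beta'\\ p\nmid\alpha-\alpha'}}f(\alpha,\beta)f'(\alpha',\beta')\,e_L\Big(\frac{(\beta-\beta')^2}{4(\alpha-\alpha')}\Big)\Big|\le Cp^{-c_1}.
$$
\end{prop}
\begin{proof}
Let $k=30s$, with $s$ a large integer. We regard the variables as $p$-adic integers.

\emph{Step 1: a normal form.} It suffices to bound the mean over $\alpha=\alpha_0+\rho$, $\alpha'=\alpha_0'+\rho'$, with $\rho,\rho'\in p\Z_p$ and $\beta,\beta'\in\Z_p$, when $c=\alpha_0-\alpha_0'$ is a fixed unit. Let $\Theta$ be the modulus of this mean. Set
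$$
z=\frac\rho{c+\rho},\qquad z'=\frac{\rho'}{c-\rho'},\qquad x=\beta(1-z),\qquad x'=\beta'(1+z').
$$
Then $c/(\alpha-\alpha')=(1-z)(1+z')/(1+zz')$, and so
$$
\frac{c\,(\beta-\beta')^2}{\alpha-\alpha'}=\frac{x^2}{1-z}+\frac{x'^2}{1+z'}+\frac{x^2z'-2xx'-x'^2z}{1+zz'} .
$$
We absorb the first two terms in $f$ and $f'$. With $z=py$ and $z'=py'$, the last term is
\begin{equation}\label{series}
\sum_{j\ge0}(-1)^jp^{2j}\big(p\,x^2y^j\cdot y'^{j+1}-2\,xy^j\cdot x'y'^j-p\,y^{j+1}\cdot x'^2y'^j\big).
\end{equation}
We give the monomial $x^iy^j$ the weight $i+2j$. Each term of \eqref{series} is a product of two monomials of the same weight, and the valuation of its coefficient is this weight minus one. Define
$$
\mathcal M=\{(i,j):0\le i\le2,\ j\ge0,\ 1\le i+2j\le k\},\qquad \mathcal G=\prod_{(i,j)\in\mathcal M}\Z/p^{k+1-i-2j},
$$
and $V(x,y)=(x^iy^j)_{(i,j)\in\mathcal M}\in\mathcal G$. The remaining exponential is then $[V(x,y),V(x',y')]$, where $[\cdot,\cdot]$ is a nondegenerate bicharacter of $\mathcal G$.

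The map $(\rho,\beta)\mapsto(z,x)$ permutes the residue classes of $p\Z_p\times\Z_p$ modulo $p^{6s}$. Moreover $|f|$ is bounded by a density with mean exactly $1$ on each class. The same holds for the primed variables. Consequently
$$
\Theta=\big|\E\,\psi(X)\psi'(X')[V(X),V(X')]\big|,
$$
where $|\psi|,|\psi'|\le1$, and $X,X'$ are independent random points of $\Z_p^2$, uniformly distributed modulo $p^{6s-1}$.

\emph{Step 2: H\"older's inequality.} Let $\mathcal M_0=\{(i,j)\in\mathcal M:i+j\le5s\}$ and $R=\#\mathcal M_0$. Choose $X_*$ with the law of $X$. Given $X_*$, choose independent points $X_{a,l}$, for $0\le a<s$ and $1\le l\le2R$, where $X_{a,l}$ has the law of $X$ conditioned on $X\equiv X_*\pmod{p^a}$. Put
$$
\Sigma=\sum_{a,l}(-1)^lV(X_{a,l}).
$$
Define $\Sigma'$ from $X'$ in the same way, independently of $\Sigma$.

For a bounded function $F$, let $F_a$ be its conditional expectation given $X$ modulo $p^a$. The conditional Jensen inequality, applied for $a=s-1,\dots,1$ in turn, gives
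$$
|\E F(X)|^{2Rs}\le\E\prod_{0\le a<s}|F_a(X_*)|^{2R}.
$$
We apply this for fixed $X'$ and expand the product, which yields $\Theta^{2Rs}\le\E_\Sigma|\E_{X'}[\Sigma,V(X')]|$. A second application, now for fixed $\Sigma$, yields
\begin{equation}\label{Theta}
\Theta^{(2Rs)^2}\le\E\,[\Sigma,\Sigma'].
\end{equation}

\emph{Step 3: the law of $\Sigma$.} Fix $X_*$ and write $X_{a,l}=X_*+p^aY_{a,l}$. The points $Y_{a,l}=(x_{a,l},y_{a,l})$ are independent and uniformly distributed modulo $p^{5s}$. A translation changes a monomial by a constant and by monomials of lower weight, which $\mathcal G$ records with higher precision. Thus $\Sigma$ determines, modulo $p^{k+1-i-2j}$, the numbers
$$
W_{ij}=\sum_{0\le a<s}p^{a(i+j)}S_{a,ij},\qquad S_{a,ij}=\sum_l(-1)^lx_{a,l}^iy_{a,l}^j .
$$

The gradients of distinct nonconstant monomials are linearly independent. Hence the Jacobian matrix of $(S_{a,ij})_{(i,j)\in\mathcal M_0}$ has an $R\times R$ minor which is a nonzero polynomial with integer coefficients. Let $\Omega$ be the event that this minor is a unit for every $a$. Its complement has probability at most $C/p$.

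Fix the variables that do not label a column of the minor. By B\'ezout's theorem and Hensel's lemma, a prescribed value of $(S_{a,ij})_{\mathcal M_0}$ modulo $p^{5s}$ is taken, with a unit minor, by at most $C$ choices of the other $R$ variables modulo $p^{5s}$. So, on the event that the minor is a unit, the law of $(S_{a,ij}\bmod p^{i+j})_{\mathcal M_0}$ is at most $C$ times the uniform law.

Given the points with first index less than $a$, the value of $W_{ij}$ modulo $p^{(a+1)(i+j)}$ determines $S_{a,ij}$ modulo $p^{i+j}$. We condition successively on $a=0,\dots,s-1$, and find that on $\Omega$ the law of $(W_{ij}\bmod p^{s(i+j)})_{\mathcal M_0}$ is at most $C$ times the uniform law. Therefore $\PP(\Omega\cap\{\Sigma=g\})\le Cp^{-H}$ for every $g\in\mathcal G$, where
$$
H=\sum_{(i,j)\in\mathcal M_0}\min\big(s(i+j),\,k+1-i-2j\big)=375s^2+O(s).
$$
Here we used that the minimum is the second term when $i+j\ge30$. On the other hand, $\log_p|\mathcal G|=675s^2+O(s)$. We fix $s$ so large that $p^{-H}\le|\mathcal G|^{-1/2}p^{-1}$.

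Up to measures of mass $C/p$, the laws of $\Sigma$ and $\Sigma'$ are then given by functions $\mu,\mu'$ on $\mathcal G$ with $\|\mu\|_{\ell^2}^2,\|\mu'\|_{\ell^2}^2\le C|\mathcal G|^{-1/2}p^{-1}$. By Plancherel's theorem,
$$
|\E\,[\Sigma,\Sigma']|\le|\mathcal G|^{1/2}\|\mu\|_{\ell^2}\|\mu'\|_{\ell^2}+C/p\le C/p .
$$
In view of \eqref{Theta}, we can take $c_1=(2Rs)^{-2}$.
\end{proof}

\section{Extremal level sets}\label{secExt}

\subsection{Reduction to an extremal sequence}
Let $D=\lambda^2$. We may assume $D\le2N+1$, since otherwise $E$ is empty. It is enough to prove Theorem \ref{thmInv} for $\theta\ge1/D$. Indeed, if $D^{-4}\le\theta<1/D$ we apply that case with $1/D\le\theta^{1/4}$ in place of $\theta$. If $\theta<D^{-4}$, then $|E|\le\theta/D\le\theta^{1/2}D^{-3}$.

Until the end of Section \ref{secInv} we suppose that the theorem is false. For each integer $i\geq2$ there is then an example with $\theta\ge1/D$ and
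$$
|E|\ge i(\log N)^i\theta^{1/i}D^{-3}.
$$
Comparing with \eqref{L6}, we see that along this sequence
$$
\theta\to0,\qquad \log N=\theta^{-o(1)},\qquad |E|=\theta^{o(1)}D^{-3}.
$$
We omit the index $i$, take it large, and pass to subsequences freely. With $k$ and $c_1$ as in Proposition \ref{propBil}, we set
\begin{equation}\label{param}
I=\lceil10k/c_1\rceil,\qquad Q=\theta^{-1/100},\qquad P=Q^{1/(kI)} .
\end{equation}
Note that $D\ge Q^{100}$.

From now on $X\lesssim Y$ means $X\le P^{o(1)}Y$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. In particular $\log N\lesssim1$. We say that a wave $u$ and a set $E$ form an \emph{extremal pair} if
$$
\|u\|_2\le1,\qquad \inf_E|u|^2\gtrsim D,\qquad |E|\gtrsim D^{-3},\qquad \sup_t|E_t|\lesssim\theta/D .
$$
By \eqref{L6} we then have $|E|\approx D^{-3}$. Our sequence is an extremal pair.

By \eqref{gcd} we can fix a prime $p\in[P,2P]$ with
\begin{equation}\label{omegap}
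\omega_p\lesssim1/p .
\end{equation}
This property persists if some coefficients $a_n$ are replaced by zero. We put $L=p^k$.

Let $(u,E)$ be an extremal pair satisfying \eqref{omegap}, and let $E^*=E\cap\{g_p\le|u|^2/2\}$. If $d$ is of either form in Lemma \ref{lemL4} and $K\geq C$, then Lemmas \ref{lemL4} and \ref{lemTail} give
\begin{align}
\#\big(E^*\cap(w+G_d)\big)&\lesssim\big(d\,g_d(w)/D\big)^2,\label{count}\\
|E^*\cap\{g_d\ge K\}|&\lesssim\omega_d/(KD^2).\label{large}
\end{align}
For squarefree $d$ the same bounds hold with $E$ in place of $E^*$. Taking $d=p$ we get
\begin{equation}\label{Estar}
|E\setminus E^*|\lesssim|E|/p .
\end{equation}

\subsection{Equidistribution of the frequencies}
\begin{prop}\label{propEq}
There is an extremal pair which satisfies \eqref{omegap} and $\omega_L\lesssim1/L$.
\end{prop}
\begin{proof}
For $1\le j\le k$ let
$$
\mu_j(n)=\max\Big(p^{-j},\sum_{n'\equiv n\ (p^j)}|a_{n'}|^2\Big).
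$$
We split the frequencies according to the powers of two $m_1\le\dots\le m_k$ for which $\mu_j(n)\in(\frac1{2m_j},\frac1{m_j}]$. There are $\lesssim1$ pieces. One of them therefore forms an extremal pair with a subset of $E$, and we rename this pair $(u,E)$. Now $m_j\le p^j$, the frequencies of $u$ lie in at most $2m_j$ classes modulo $p^j$, and $\omega_{p^j}\le1/m_j$. We shall prove that $m_j\approx p^j$ for all $j\le k$.

By the Cauchy--Schwarz inequality, $g_{p^j}\gtrsim D/m_j$ on $E$. By \eqref{Estar} and \eqref{large}, after discarding at most half of $E$ we may assume that $E=E^*$ and that
$$
g_{p^j}\approx D/m_j\quad\text{on }E,\qquad 1\le j\le k .
$$
Let $n_j$ be the largest number of points of $E$ in a coset of $G_{p^j}$. By \eqref{count}, $n_j\lesssim(p^j/m_j)^2$. On the other hand, $E$ lies in a $G_{p^j}$-invariant set $\{g_{p^j}\gtrsim D/m_j\}$, which has measure $\lesssim m_j^2D^{-3}$ by Lemma \ref{lemTail}. Hence $|E|\lesssim n_jp^{-2j}m_j^2D^{-3}$, and so
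\begin{equation}\label{nj}
n_j\approx(p^j/m_j)^2 .
\end{equation}

For $j=1$, \eqref{omegap} and \eqref{large} give $|E|\lesssim m_1p^{-1}D^{-3}$. Thus $m_1\approx p$.

Suppose next that $m_2\approx p$. For the original wave, each occupied class modulo $p^2$ then has mass $\gtrsim1/p$, and lies in a class modulo $p$ of mass $\lesssim1/p$. The occupied classes can therefore be divided into $\lesssim1$ sets $\Xi$ as in Proposition \ref{propSP}. We apply that proposition to \eqref{local}, on a coset containing $n_2$ points of $E$, and get
$$
n_2D^3\lesssim p^4\,p^{1-c_2}(D/p)^3 .
$$
This contradicts \eqref{nj}. So $m_2\ge p^{1+c}$ for some fixed $c\in(0,\frac12)$.

Finally let $j\ge2$ and suppose that $m_{j-1}\approx p^{j-1}$, so that $n_{j-1}\lesssim1$. We have $m_j\ge p^{j/2+c}$, by the previous paragraph if $j=2$, and because $m_j\ge m_{j-1}$ if $j\ge3$. Consider the vectors $(e_{p^j}(\alpha b^2+\beta b))_b$ attached by \eqref{local} to $n_j$ points of $E$ in one coset of $G_{p^j}$. If two of the points lie in different cosets of $G_{p^{j-1}}$, the scalar product of their vectors is a Gauss sum of modulus $p^{j/2}$ or $0$. Bounding the norm of the Gram matrix by its row sums, we obtain
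$$
n_jD\lesssim\frac D{m_j}\big(n_{j-1}p^j+n_jp^{j/2}\big).
$$
The last term can be absorbed, and so $n_j\lesssim p^j/m_j$. By \eqref{nj} this forces $m_j\approx p^j$.
\end{proof}

\subsection{Discretization and first counting bounds}
Let $(u,E)$ be given by Proposition \ref{propEq}. The oscillation of $u$ on the squares of the grid of mesh $N^{-4}$ is $o(1)$. In each time strip of the grid we keep the squares that meet $E$, or just $\lceil N^4\sup_t|E_t|\rceil$ of them if there are more. Their union has measure at least $|E|$. Its slices have measure $\lesssim\theta/D$, because $N^{-4}\le D^{-2}\le\theta/D$. We then keep a quarter of these squares and multiply $u$ by a fourth root of unity. In this way we may assume that $\one_E$ is a step function and that
\begin{equation}\label{real}
\operatorname{Re}u\gtrsim D^{1/2}\qquad\text{on }E .
\end{equation}
This extremal pair is fixed from now on. We set
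$$
\sigma=|E|\approx D^{-3},\qquad \cN_d(w)=\#\big(E\cap(w+G_d)\big).
$$

Below, $w$ is a uniformly distributed point of $E$, independent of the random modulus. We say that $X\lesssim Y$ \emph{typically} if for every $\varepsilon>0$ there is $c>0$ such that eventually $\PP(X>P^\varepsilon Y)\le P^{-c}$. In that case, given any sequence $\eta\gtrsim1$, a diagonal argument provides $Z\lesssim1$ with $\PP(X>ZY)\le\eta$.

\begin{lemma}\label{lemFew}
Let $d$ be a random modulus, or the product of $L$ and a random prime larger than $p$. Then $\cN_d\lesssim\max(1,d/D)^2$ typically.
\end{lemma}
\begin{proof}
In both cases $\E\,\omega_d\lesssim1/d$, by \eqref{gcd} and Proposition \ref{propEq}. Let $K=P^\varepsilon\max(1,D/d)$, and call a point of $E$ good if it belongs to $E^*\cap\{g_d<K\}$. By \eqref{large} and \eqref{Estar}, $w$ fails to be good with probability $\lesssim P^{-\varepsilon}+P^{-1}$. The probability that fewer than half of the points of $E\cap(w+G_d)$ are good is at most twice as large. Outside this event, \eqref{count} gives $\cN_d\lesssim(dK/D)^2$.
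\end{proof}

\section{Isolation of the points of an extremal set}\label{secIso}

\subsection{Moduli larger than $D$}
The next proposition is the only place where the bound on the slices of $E$ is used.

\begin{prop}\label{propIso}
Let $d=\ell_0m$ be a random modulus, where $\ell_0$ is a prime with $D/Q\le\ell_0\le D$ and $m\le Q$. Then $\cN_d\lesssim1$ typically.
\end{prop}
\begin{proof}
Suppose not. By dyadic pigeonholing, along a subsequence there is $J_0$ such that the event $\{J_0\le\cN_d<2J_0\}$ has probability $\eta\gtrsim1$, and $J_0$ is at least a fixed positive power of $P$. By Lemma \ref{lemFew},
\begin{equation}\label{J0}
J_0\lesssim(d/D)^2\lesssim Q^2 .
\end{equation}

\emph{Step 1: selection of points with distinct times.} Let $H_d=(\frac1m\Z/\Z)\times(\frac1d\Z/\Z)\subset G_d$. By Lemma \ref{lemFew} we can choose $Z_0\lesssim1$ such that $w$ lies outside $E_m=E\cap\{\cN_m\le Z_0\}$ with probability at most $\eta/8$. By Parseval's identity,
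$$
\int_{E_m}\#\big(E_m\cap(w+H_d)\big)\,dw=md\sum_{m\mid\tau,\ d\mid\xi}|\widehat{\one_{E_m}}(\tau,\xi)|^2 .
$$
The terms with $\xi=0$ contribute at most
$$
md\int|E_t|^2dt\lesssim Q^2\theta\sigma\le\sigma .
$$
For the other terms we average over $\ell_0$, which is independent of $m$. By \eqref{gcd} and \eqref{step} their mean is $\lesssim m^2\|A_m\one_{E_m}\|_2^2\le Z_0\sigma$.

By Markov's inequality there is $Z\lesssim1$ such that, with probability at least $1-\eta/4$, the point $w$ belongs to $E_m$ and $\#(E_m\cap(w+H_d))\le Z$. Call such points good. Consider the cosets of $G_d$ on which $J_0\le\cN_d<2J_0$ and at least half of the points of $E$ are good. They carry probability at least $\eta/2$. In each of them we select $J=\lceil J_0/(2Z)\rceil$ points of $E$ lying in distinct cosets of $H_d$. The selection can be made square by square, on the grid of mesh $1/(dN^4)$.

Let $f_d$ be the indicator function of the selected points. It is a step function, and
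\begin{equation}\label{fd}
\E\int f_d\gtrsim\sigma,\qquad \|A_df_d\|_2^2\le J\sigma d^{-2},\qquad \sum_{d'\mid d}|\langle K_{d'}f_d,f_d\rangle|\le C\sigma .
\end{equation}
For the last bound we use \eqref{kernel}. The term $d'=1$ is at most $\sigma$, and the terms with $1<d'\mid m$ vanish. Each term with $\ell_0\mid d'$ is at most $J\ell_0^{-1/2}\sigma\le\sigma$.

We define $T$ and $M$ by
$$
T=J^{1/8},\qquad d=T^2DM .
$$
Then $T$ is at least a fixed positive power of $P$, and $T^2\lesssim M\lesssim Q$ by \eqref{J0}.

\emph{Step 2: a test function.} Let $f=\E f_d$ and $U=\Pi f$. We claim that there is a function $b$, independent of the value of $d$, such that
\begin{equation}\label{b}
\|b\|_\infty\le M,\qquad \|b\|_1+\|b\|_2^2\lesssim M^{-3},\qquad |\langle U,b\rangle|\gtrsim(DM)^{-5/2}.
\end{equation}

We have $0\le f\le\one_E$, and by \eqref{real}, $\|U\|_2\ge|\langle f,u\rangle|\gtrsim D^{-5/2}$. As $f$ is an average of bounded step functions, $|\hat f(\xi^2,\xi)|\le N^{O(1)}\xi^{-2}$ for $\xi\neq0$. So $U$ differs by $O(N^{-10})$, uniformly, from its part with frequencies $|\xi|\le N^{O(1)}$. Hence \eqref{L6} gives $\|U\|_6\lesssim\|U\|_2$.

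Let $\ell$ be a random prime of size $S=D/M$. By Lemma \ref{lemFew} we can choose $Z_1\lesssim1$ so that the sets $E_\ell=E\cap\{\cN_\ell\le Z_1\}$ satisfy $\|U\|_6\,\E|E\setminus E_\ell|^{5/6}\le\frac12\|U\|_2^2$. Put
$$
b_0=S^{5/2}\,\E\,\frac{K_\ell(f\one_{E_\ell})}{\varphi(\ell)} .
$$
Since $K_\ell U=\varphi(\ell)U$ and $\langle f,U\rangle=\|U\|_2^2$, H\"older's inequality gives
$$
|\langle b_0,U\rangle|\ge\tfrac12S^{5/2}\|U\|_2^2\gtrsim M^{-5/2}\|U\|_2 .
$$
By \eqref{Kprop}, $|b_0|\le CS^3\,\E A_\ell\one_{E_\ell}$. Thus $\|b_0\|_1\lesssim S^3\sigma\approx M^{-3}$, and by \eqref{av1},
$$
\|b_0\|_2^2\lesssim S^6\big(\sigma^2+\sigma S^{-3}\big)\lesssim M^{-3}.
$$
Let $b=b_0\one_{\{|b_0|\le M\}}$. Then $\|b_0-b\|_{6/5}\lesssim(M^{-4/5}M^{-3})^{5/6}=M^{-2/3}M^{-5/2}$. So $\langle b_0-b,U\rangle$ is negligible compared with $\langle b_0,U\rangle$, and \eqref{b} follows.

\emph{Step 3: square root cancellation in $K_df_d$.} Identify one of the selected cosets with $(\Z/d)^2$. The selected points $(\alpha_i,\beta_i)$, $1\le i\le J$, have $\alpha_i$ distinct modulo $\ell_0$. By \eqref{kernel} and the Chinese remainder theorem,
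$$
F(\alpha,\beta):=d^{1/2}K_df_d(\alpha,\beta)=\sum_{i:\ \ell_0\nmid\alpha_i-\alpha}\zeta_i\,e_{\ell_0}\Big(\frac{(\beta_i-\beta)^2}{4m(\alpha_i-\alpha)}\Big),
$$
where $|\zeta_i|\le1$ and $\zeta_i$ depends only on $\alpha$ and on $\beta$ modulo $m$.

Let $\kappa$ be a bounded positive integer. We expand $|F|^{2\kappa}$ and average first over $\beta$ modulo $\ell_0$. The term with indices $i_1,\dots,i_\kappa,i_1',\dots,i_\kappa'$ is at most $\ell_0^{-1/2}$, unless
$$
\sum_{l=1}^\kappa\Big(\frac1{\alpha_{i_l}-\alpha}-\frac1{\alpha_{i_l'}-\alpha}\Big)\equiv0\pmod{\ell_0}.
$$
If the second list of indices is not a permutation of the first, this rational function of $\alpha$ has a pole, and so it has at most $2\kappa$ zeros. The mean of $|F|^{2\kappa}$ over the coset is therefore at most $C_\kappa(J^\kappa+J^{2\kappa}\ell_0^{-1/2})$.

Take the least $\kappa$ with $T^{2\kappa}\ge Q^6$, which is bounded along the sequence. Then $J^\kappa\le Q^{24}J\le Q^{27}$, whereas $\ell_0\ge Q^{99}$. By Markov's inequality, $|F|\le TJ^{1/2}$ outside a fraction $\lesssim Q^{-6}$ of the coset. Everywhere we have $|F|\le J$.

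On the selected cosets $A_df_d=J/d^2$, and elsewhere $K_df_d=0$. It follows that
\begin{equation}\label{cancel}
\frac{|K_df_d|}{\varphi(d)}\le Cd^{1/2}TJ^{-1/2}A_df_d+R_d,\qquad \|R_d\|_1\lesssim Q^{-6}d^{1/2}\sigma .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{av2}, \eqref{fd} and \eqref{b},
$$
\Big|\Big\langle U-\E\frac{K_df_d}{\varphi(d)},\,b\Big\rangle\Big|\lesssim d^{-1}\sigma^{1/2}M^{-3/2}\approx T^{-2}(DM)^{-5/2}.
$$
By \eqref{av1}, \eqref{fd} and \eqref{b},
$$
\langle\E A_df_d,|b|\rangle\lesssim\sigma M^{-3}+(J\sigma d^{-3})^{1/2}M^{-3/2}.
$$
We combine these bounds with \eqref{cancel} and $\|b\|_\infty\le M$, and substitute $d=T^2DM$. This gives
$$
|\langle U,b\rangle|\lesssim\big(T^{-2}+T^2J^{-1/2}+T^{-1}+Q^{-6}TM^4\big)(DM)^{-5/2}\lesssim T^{-1}(DM)^{-5/2},
$$
which contradicts \eqref{b}.
\end{proof}

\subsection{Moduli divisible by $L$}
The multiples of $L$ are too sparse for the preceding averaging argument. We reach them by convexity. From now on
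\begin{equation}\label{M}
M=L^{1/2}p^{-c_1/2},\qquad J=p^{c_1/2}.
\end{equation}

\begin{prop}\label{propL}
Let $d=\ell_0\ell_1$, where $\ell_0$ and $\ell_1$ are random primes of sizes $D/L$ and $L/M$. Then $\PP(\cN_{dL}\le J)\ge\frac12$.
\end{prop}
\begin{proof}
Set $\cH(m)=\sigma^{-1}\int_E\log\cN_m$. For pairwise coprime $m_0,m_1,m_2$ we claim that
\begin{align}
\cH(m_0m_1)&\le\cH(m_0)+2\log m_1,\label{ent1}\\
\cH(m_0m_1)+\cH(m_0m_2)&\le\cH(m_0)+\cH(m_0m_1m_2).\label{ent2}
\end{align}
Identify a coset of $G_{m_0m_1m_2}$ with $G_{m_0}\times G_{m_1}\times G_{m_2}$, and let $(X_0,X_1,X_2)$ be a uniformly chosen point of $E$ in it. The means of $\log\cN_m$ for $m=m_0$, $m_0m_1$, $m_0m_2$ and $m_0m_1m_2$ are the Shannon entropies
$$
H(X_0\mid X_1,X_2),\qquad H(X_0,X_1\mid X_2),\qquad H(X_0,X_2\mid X_1),\qquad H(X_0,X_1,X_2).
$$
On this coset, \eqref{ent1} is the inequality $H(X_1\mid X_2)\le\log|G_{m_1}|$, and \eqref{ent2} is the inequality $H(X_1,X_2)\le H(X_1)+H(X_2)$. Integration over the cosets proves the claim.

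Choose distinct random primes $\ell_1,\dots,\ell_I$ of size $L/M$, and let $m=\ell_1\cdots\ell_I$. By \eqref{param}, $m\le P^{kI}=Q$, and $D/Q\le\ell_0\le D$. We iterate \eqref{ent2} and then use \eqref{ent1}:
$$
\sum_{i=1}^I\big(\cH(\ell_0\ell_iL)-\cH(\ell_0L)\big)\le\cH(\ell_0mL)\le\cH(\ell_0m)+2\log L .
$$
By Lemma \ref{lemFew} and Proposition \ref{propIso}, both $\E\,\cH(\ell_0L)$ and $\E\,\cH(\ell_0m)$ are $o(\log p)$. The exceptional events do not affect this, since the logarithms of the counts are always $O(\log N)\lesssim1$. By symmetry,
$$
\E\,\cH(\ell_0\ell_1L)\le\Big(\frac{2k}I+o(1)\Big)\log p\le\frac{c_1}4\log p ,
$$
and we conclude by Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{thmInv}}\label{secInv}
Let $d$ be the random modulus of Proposition \ref{propL}, which has size $D/M$. Let $E_d=E\cap\{\cN_{dL}\le J\}$, so that $\E|E_d|\ge\sigma/2$. We define
$$
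\nu=\frac1\sigma\,\E A_d\one_{E_d},\qquad b=\frac1{C\sigma d^{1/2}}\,\E\,\frac{K_d\one_{E_d}}{\varphi(d)} .
$$
If $C$ is large enough, \eqref{Kprop} and \eqref{real} give
$$
|b|\le\nu,\qquad \int\nu\le1,\qquad |\langle b,u\rangle|\gtrsim(D/d)^{1/2}=M^{1/2}.
$$
Since $\Pi_Lu=u$ and $\|u\|_2\le1$, the last identity in \eqref{Kprop} yields
\begin{equation}\label{lower}
LM\lesssim L\|\Pi_Lb\|_2^2=\sum_{j=0}^k\langle K_{p^j}b,b\rangle .
\end{equation}

We now bound the right-hand side. For $0\le j\le k$ we have $\|A_{dp^j}\one_{E_d}\|_2^2\le J\sigma(dp^j)^{-2}$. Hence \eqref{av1}, applied to $f_d=A_{p^j}\one_{E_d}$, gives
\begin{equation}\label{spread}
\Big\|A_{p^j}\nu-\int\nu\Big\|_2^2\lesssim\frac J{\sigma d^3p^{2j}}\approx JM^3p^{-2j}.
\end{equation}
By \eqref{Kprop}, for all functions $f$ and $f'$,
\begin{equation}\label{triv}
|\langle K_{p^j}f,f'\rangle|\le p^{3j/2}\big\|A_{p^j}|f|\big\|_2\,\big\|A_{p^j}|f'|\big\|_2 .
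\end{equation}
The terms of \eqref{lower} with $j<k$ are therefore $\lesssim L^{3/2}p^{-3/2}+JM^3$.

For the term $j=k$, let $L'=L^{4/5}$. We write $b=b_1+b_2$, where $b_2$ is the restriction of $b$ to the $G_{L'}$-invariant set $\{A_{L'}\nu>2\}$. Then
$$
A_{L'}|b_1|\le2,\qquad A_{L'}|b_2|\le2\Big|A_{L'}\nu-\int\nu\Big| .
$$
By \eqref{spread}, \eqref{M} and $k\geq30$,
$$
\big\|A_L|b_2|\big\|_2^2\le\big\|A_{L'}|b_2|\big\|_2^2\lesssim JM^3L^{-8/5}\le p^{-2}.
$$
By \eqref{triv}, the parts of $\langle K_Lb,b\rangle$ that involve $b_2$ are $\lesssim L^{3/2}p^{-1}$.

Identify a coset of $G_L$ with $(\Z/L)^2$. The residue classes modulo $p^{k/5}$ are exactly the cosets of $G_{L'}$. So $b_1/2$ and its conjugate satisfy the hypothesis of Proposition \ref{propBil} on every coset of $G_L$. As $L$ is a square, \eqref{kernel} gives
$$
|\langle K_Lb_1,b_1\rangle|\le CL^{3/2}p^{-c_1}.
$$

Inserting these bounds in \eqref{lower}, we find $LM\lesssim L^{3/2}p^{-c_1}+JM^3$. By \eqref{M}, each term on the right equals $LMp^{-c_1/2}$. Thus $1\lesssim p^{-c_1/2}$, which is impossible. The sequence of counterexamples considered in Section \ref{secExt} does not exist, and Theorem \ref{thmInv} is proved. \qed

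\section{Proof of Theorem \ref{thmStr}}\label{secStr}
Let $r_0=6+4c_0$, let $(q_0,r_0)$ be admissible, and let $\|a\|_{\ell^2}=1$. Admissibility means that
$$
q_0\Big(1-\frac2{r_0}\Big)=4,\qquad \frac{q_0}{r_0}=\frac1{1+c_0}>1-c_0 .
$$
For dyadic $\lambda\ge1$ let $E^\lambda=\{|u|\ge\lambda\}$. By conservation of mass, $\lambda^2|E^\lambda_t|\le1$. For dyadic $\theta\le1$ let
$$
\mathcal T_\theta=\{t\in\T:\ \theta/2<\lambda^2|E^\lambda_t|\le\theta\}.
$$
Theorem \ref{thmInv}, applied to $E^\lambda\cap(\mathcal T_\theta\times\T)$, gives $|\mathcal T_\theta|\le C(\log N)^C\theta^{c_0-1}\lambda^{-4}$. Therefore
$$
\|\lambda\one_{E^\lambda}\|_{L^{q_0}_tL^{r_0}_x}^{q_0}\le\sum_\theta|\mathcal T_\theta|\,\lambda^4\theta^{q_0/r_0}\le C(\log N)^C\sum_\theta\theta^{c_0-1+q_0/r_0}\le C(\log N)^C .
$$
We have $|u|\le1+2\sum_\lambda\lambda\one_{E^\lambda}$, and only $O(\log N)$ of the sets $E^\lambda$ are nonempty. This proves \eqref{Strlog} for $r=r_0$. The case $r<r_0$ follows by interpolation with $L^\infty_tL^2_x$.

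For $r>r_0$ we have $q<q_0$, and the inequalities of H\"older and Bernstein give
$$
\|u\|_{L^q_tL^r_x}\le CN^{\frac1{r_0}-\frac1r}\|u\|_{L^{q_0}_tL^{r_0}_x}.
$$
The statements in Sobolev spaces follow by summing over dyadic frequency blocks. \qed

\end{document}
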